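\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coef}{coef}
\DeclareMathOperator{\td}{tr.deg}
\DeclareMathOperator{\rr}{rat.rk}
\DeclareMathOperator{\gr}{gr}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
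\newtheorem{example}[subsubsection]{Example}
\newtheorem{setup}[subsubsection]{Setup}
\numberwithin{equation}{section}

\title[Second-order approximation]{Second-order approximation of Abhyankar valuation ideals and big linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a normal variety in any characteristic, we show that the ideals of an Abhyankar valuation centered at a closed point, and the sections of multiples of a big divisor, are approximated by products of elements of degree $m$ with relative error $O(1/m^2)$. The estimate is uniform in the number of factors, and its order is optimal. It gives the sharp rate in Fujita's approximation theorem, and it bounds the number of generators in each degree of section rings and rings of invariants. We also characterize Abhyankar valuations by a containment of valuation ideals.
\end{abstract}

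\maketitle

Fix an algebraically closed field $k$ of any characteristic. Let $\nu$ be a real-valued valuation centered on the local ring $A$ of a point of an $n$-dimensional variety over $k$, and put $\fa_m=\{f\in A:\nu(f)\ge m\}$. When $A$ is regular and $\nu$ is Abhyankar, Ein, Lazarsfeld and Smith \cite{ELS03} in characteristic $0$, and Datta \cite{Dat17} in characteristic $p$, found a constant $e$ with
$$\fa_m^\ell\subseteq\fa_{\ell m}\subseteq\fa_{m-e}^\ell\qquad\text{for all }m,\ell.$$
If the center is a closed point, these containments show that $\fa_m^\ell$ approximates $\fa_{\ell m}$ with a relative error of order $1/m$ in colength.

We prove that the error is in fact of order $1/m^2$, and that this holds on every normal variety. For a dense value group we let the indices of the factors vary slightly. Given $\eps>0$, define
$$\fa_{m,\eps}^{\langle\ell\rangle}\coloneqq\sum_{\substack{m_1+\dots+m_\ell=\ell m\\ |m_i-m|<\eps}}\fa_{m_1}\cdots\fa_{m_\ell},\qquad\text{so that}\qquad \fa_m^\ell\subseteq\fa_{m,\eps}^{\langle\ell\rangle}\subseteq\fa_{\ell m}\cap\fa_{m-\eps}^\ell.$$
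Divisorial valuations are normalized to have value group $\mathbb Z$. For them, $\fa_{m,1}^{\langle\ell\rangle}=\fa_m^\ell$ when $m$ is an integer.

\begin{mainthm}\label{A}
Let $\nu$ be a real-valued Abhyankar valuation centered at a closed point of a normal variety of dimension $n\ge2$. Let $\eps=1$ if $\nu$ is divisorial, and let $\eps>0$ be arbitrary otherwise. There is a constant $C$ such that, for all real $m\ge1$ and all $\ell\in\mathbb N$,
$$\length\big(\fa_{\ell m}/\fa_{m,\eps}^{\langle\ell\rangle}\big)\le C\ell^nm^{n-2}.$$
In particular, if $\nu$ is divisorial and $m\in\mathbb N$, then
$$\length(\fa_{\ell m}/\fa_m^\ell)\le C\ell^nm^{n-2}\qquad\text{and}\qquad 0\le \frac{e(\fa_m)}{m^n}-\vol(\nu)\le\frac{n!\,C}{m^2}.$$
\end{mainthm}

Here $e(\fa_m)$ is the Hilbert--Samuel multiplicity, and $\vol(\nu)=\lim n!\length(A/\fa_m)/m^n$. The gain comes from a form of the Ein--Lazarsfeld--Smith containment in which no value is lost. This exact form has a converse.

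\begin{mainthm}\label{B}
Let $A$ be a normal local domain of positive dimension, essentially of finite type over $k$, and let $\nu$ be a real-valued valuation centered on $A$. The following are equivalent.
\begin{enumerate}
\item $\nu$ is Abhyankar.
\item There exist a nonzero $c\in A$ and $\eps>0$ such that, for all real $m\ge0$ and all $\ell\in\mathbb N$,
$$c^\ell\,\fa_{\ell m}\subseteq\fa_{m+\nu(c),\,\eps}^{\langle\ell\rangle}.$$
\end{enumerate}
If (1) holds, then any $\eps$ as in Theorem \ref{A} can be used in (2).
\end{mainthm}

Subadditivity on singular varieties is known to require a multiplier, usually taken from the Jacobian ideal \cite{Tak06,Blu18}. What distinguishes (2) is that the indices on the right add up to exactly $\ell m+\nu(c^\ell)$.

The global counterpart of uniform approximation is Fujita's theorem \cite{Fuj94,Tak07,LM09}. It says that $(mL)^{[n]}/m^n\to\vol(L)$ for a big divisor $L$. For large $m$, the moving self-intersection number $(mL)^{[n]}$ is the degree of the image of the map given by $|mL|$.

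\begin{mainthm}\label{C}
Let $L$ be a big integral Weil divisor on a normal projective variety $X$ of dimension $n\ge2$. There are constants $m_0$ and $C$ such that, for all $\ell\in\mathbb N$ and all integers $m_1,\dots,m_\ell\ge m_0$ with sum $N$,
$$\dim\operatorname{coker}\Big(\bigotimes_{i=1}^\ell H^0(X,m_iL)\longrightarrow H^0(X,NL)\Big)\le C\ell^2N^{n-2}.$$
Consequently, for all large $m$,
$$0\le\vol(L)-\frac{(mL)^{[n]}}{m^n}\le\frac{n!\,C}{m^2}.$$
\end{mainthm}

Section rings and rings of invariants need not be finitely generated \cite{Zar62,Nag59}. Our estimates limit this failure in every degree.

\begin{maincor}\label{D}
Let $n\ge2$. Let $R$ be either the section ring of a big $\mathbb Q$-divisor on a normal projective variety of dimension $n$, or a ring of invariants $k[V]^G$ of transcendence degree $n+1$, where $G$ is any subgroup of $\operatorname{GL}(V)$. Then a minimal homogeneous generating set of $R$ has $O(N^{n-2})$ elements of degree $N$.
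\end{maincor}

For instance, a ring $k[V]^G$ of transcendence degree three needs a bounded number of generators in each degree. The exponent $n-2$ is optimal in Theorems \ref{A} and \ref{C}, and for section rings in Corollary \ref{D} (Subsection \ref{examples}).

The multiplier ideal proof of Fujita's theorem \cite{DEL00} gives up a fixed divisor from $mL$, and so leads to errors of order $1/m$. Uniform estimates of this kind appear in \cite[\S5]{BJ20}, and Fujita approximations with additional control are constructed in \cite{Tru26,Wu26}. We know of no earlier statement of the rate $1/m^2$. For smooth complex $X$, the last inequality of Theorem \ref{C} should also be accessible by combining \cite{DEL00} with the orthogonality results of \cite{BFJ09}. The bound for a fixed number of factors, even for $\ell=2$, is finer than a statement about volumes.

Our starting point is an identity that writes a rational function as a sum of products of $\ell$ smaller functions. It is an elementwise form of the subadditivity of test ideals \cite{HY03,Tak06}. It uses the description of test ideals by coefficients in a $p$-basis \cite{BMS08}, and the splitting of a Frobenius power into factors as in \cite{HH02}. We apply the identity in two coordinate systems to obtain two coprime multipliers in a Krull ring. This bounds the error by a second difference of a Hilbert function, which we estimate with Okounkov bodies \cite{LM09}.

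\noindent\textbf{Structure of the paper:} Section \ref{conv} fixes notation. Section \ref{abh} constructs coordinates adapted to Abhyankar valuations, and Section \ref{charp} contains two computations with Frobenius. The factorization theorem, on which everything else rests, is in Section \ref{fact}. Theorem \ref{B} is proved in Section \ref{proofB}. Section \ref{rings} treats section rings, and Section \ref{cons} proves Theorems \ref{A} and \ref{C} and Corollary \ref{D}, and gives examples.

\section{Conventions}\label{conv}

We write $\mathbb N=\{1,2,\dots\}$. Throughout, $K/k$ is a finitely generated extension of transcendence degree $n\ge1$, and valuations are trivial on $k$. A \emph{model} is a normal projective variety with function field $K$. We identify a prime divisor $E$ with the valuation $\ord_E$. Any finitely many models are dominated by a single model, on which all their prime divisors appear.

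Spaces of sections $H^0(X,D)$ are regarded as subspaces of $K$, and a product of subspaces means the span of the products of their elements. The section ring of a $\mathbb Q$-divisor $L$ is $R(X,L)=\bigoplus_{N\ge0}H^0(X,\lfloor NL\rfloor)t^N\subseteq K[t]$. The divisor $L$ is big exactly when this ring has fraction field $K(t)$. In that case $|\lfloor NL\rfloor|$ is birational for all large $N$. The limits defining $\vol(L)$ and $\vol(\nu)$ exist by \cite{LM09}.

For a valuation $w$, a tuple $x\in(K^\times)^n$ and a real vector $\gamma\in\mathbb R^n$, we abbreviate $w(x^\gamma)\coloneqq\sum_j\gamma_jw(x_j)$. Floors of vectors are taken coordinatewise.

\section{Abhyankar valuations}\label{abh}

\subsection{Valuations and frames}
Let $\nu$ be a valuation of $K/k$ of any rank, with value group $\Gamma_\nu$ and residue field $\kappa_\nu$. Abhyankar's inequality states that $\rr\nu+\td\kappa_\nu/k\le n$, and $\nu$ is \emph{Abhyankar} if equality holds. Then $\Gamma_\nu$ is free of finite rank and $\kappa_\nu/k$ is finitely generated. The Abhyankar valuations of rational rank one are the divisorial ones. See \cite[\S2]{Dat17} for these facts.

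Besides real-valued valuations we use \emph{flag valuations along a prime divisor} $P$ of a model $X$. Choose a closed point of $P$ at which $X$ and $P$ are smooth, and regular parameters $y_1,\dots,y_n$ there with $P=\{y_1=0\}$. Taking the lexicographically smallest exponent of a power series defines a valuation $\mu\colon K^\times\to\mathbb Z^n$. It is Abhyankar, its residue field is $k$, and its first coordinate is $\ord_P$.

\begin{definition}
A \textbf{frame} is a tuple $x\in(K^\times)^n$ such that
$$\omega_x\coloneqq\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}\ne0.$$
For a prime divisor $E$, put
$$A_x(E)=1+\ord_E(\omega_x),\qquad b_x(E)=|A_x(E)|+\sum_j|\ord_E(x_j)|.$$
We call $E$ \textbf{plain} for $x$ if $\ord_E(\omega_x)=0$ and $\ord_E(x_j)=0$ for all $j$.

Let $\nu$ be Abhyankar of rational rank $\rho$. A tuple $x$ is \textbf{adapted} to $\nu$ if $\nu(x_1),\dots,\nu(x_\rho)$ is a basis of $\Gamma_\nu$, and $x_{\rho+1},\dots,x_n$ are units whose residues form a separating transcendence basis of $\kappa_\nu/k$.
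\end{definition}

On a given model, all but finitely many prime divisors are plain. Adapted tuples exist because $k$ is perfect. The tuples adapted to the trivial valuation are the frames.

\subsection{Local uniformization}

\begin{theorem}[{\cite[Theorem 1.1]{KK05}}]\label{KK}
Let $\nu$ be an Abhyankar valuation of $K/k$ of rational rank $\rho$, and let $Z$ be a finite set of nonzero elements of its valuation ring. On some model, the center of $\nu$ has a regular local ring $\mathcal O$ of dimension $\rho$, with regular parameters $z_1,\dots,z_\rho$ such that every element of $Z$ is a unit of $\mathcal O$ times a monomial in the $z_j$.
\end{theorem}

\begin{lemma}\label{monomial}
Let $x$ be adapted to a nontrivial Abhyankar valuation $\nu$, and let $f\in K^\times$. Then $x$ is a frame, and the model in Theorem \ref{KK} can be chosen so that:
\begin{enumerate}
\item $f,x_1,\dots,x_n$ are units of $\mathcal O$ times Laurent monomials in the $z_j$;
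\item the prime divisor $E_j$ through the center defined by $z_j$ has $A_x(E_j)=0$;
\item every other prime divisor $E$ through the center is plain and has $\ord_E(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite[\S2.3]{Dat17}, let $Z$ contain lifts of generators of $\kappa_\nu$, together with each of $f,x_1,\dots,x_n$ or its inverse. This gives (1). Moreover, $\mathcal O$ has residue field $\kappa_\nu$, and the $\nu(z_j)$ form a basis of $\Gamma_\nu$. Hence $x_{\rho+1},\dots,x_n$ are units of $\mathcal O$, and the exponent matrix $M$ of $x_1,\dots,x_\rho$ lies in $\operatorname{GL}_\rho(\mathbb Z)$.

By the conormal sequence, $dz_1,\dots,dz_\rho,dx_{\rho+1},\dots,dx_n$ generate $\Omega_{\mathcal O/k}$. This module is free of rank $n$, so they form a basis. Now express the forms $dx_j/x_j$ in terms of
$$\frac{dz_1}{z_1},\dots,\frac{dz_\rho}{z_\rho},\frac{dx_{\rho+1}}{x_{\rho+1}},\dots,\frac{dx_n}{x_n}.$$
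The resulting matrix has entries in $\mathcal O$. Modulo the maximal ideal it is block triangular, with diagonal blocks $M$ and the identity. Thus $z_1\cdots z_\rho\,\omega_x$ generates $\Omega^n_{\mathcal O/k}$. This shows that $x$ is a frame and proves (2) and (3).
\end{proof}

\begin{lemma}\label{frames}
Let $\nu$ be a real-valued Abhyankar valuation, possibly trivial, and let $\eps$ be as in Theorem \ref{A}. There is a frame $x$ adapted to $\nu$ with $\sum_j|\nu(x_j)|\le\eps$. One can require in addition either of the following.
\begin{enumerate}
\item Finitely many given prime divisors, none equivalent to $\nu$, are plain for $x$.
\item For a given flag valuation $\mu$ along a prime divisor not equivalent to $\nu$, the vectors $\mu(x_1),\dots,\mu(x_n)$ are the standard basis of $\mathbb Z^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear if $\Gamma_\nu$ has rank at most one. Otherwise, the Euclidean algorithm applied to two elements of a basis of $\Gamma_\nu$ makes both arbitrarily small. Reducing the other basis elements modulo one of these makes them small too.

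If $\nu$ is nontrivial, multiplying each $x_j$ by an element congruent to $1$ at $\nu$ preserves adaptedness and the values $\nu(x_j)$. By weak approximation, we can therefore also arrange that $\ord_P(x_j/y_j-1)\ge2$ at each given divisor $P$, for any tuple $y$ depending on $P$.

For (1), take $y=(1+z,u_2,\dots,u_n)$, where $z$ is a uniformizer at $P$ and the $u_j$ lift a separating transcendence basis of $k(P)$. Then the $x_j$ are units at $P$ and $dx_j\equiv dy_j$ modulo $z$, so $P$ is plain. For (2), take the parameters $y$ that define $\mu$. Then $\mu(x_j)=\mu(y_j)$, so $x$ is adapted to $\mu$. In both cases $x$ is a frame, which is all that is required when $\nu$ is trivial.
\end{proof}

\section{Characteristic $p$ preliminaries}\label{charp}

In this section $k$ has characteristic $p>0$, $x$ is a frame, and $q$ is a power of $p$.

\subsection{Coefficients in a $p$-basis}
Since the $dx_j$ form a basis of $\Omega_{K/k}$, the $x_j$ form a $p$-basis of $K$. Thus each $h\in K$ has a unique expansion
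$$h=\sum_{\alpha\in\{0,\dots,q-1\}^n}x^\alpha\varphi_\alpha(h)^q,\qquad\varphi_\alpha(h)\in K.$$

\begin{lemma}\label{identity}
If $a_1,\dots,a_\ell$ are nonnegative integers with sum $q$, then for $f\in K^\times$,
$$f=\sum_{\alpha_1+\dots+\alpha_\ell\,\in\, q\mathbb Z^n}x^{(\alpha_1+\dots+\alpha_\ell)/q}\,\varphi_{\alpha_1}(f^{a_1})\cdots\varphi_{\alpha_\ell}(f^{a_\ell}).$$
\end{lemma}

\begin{proof}
Expand each factor in $f^q=f^{a_1}\cdots f^{a_\ell}$ and apply the additive map $\varphi_0$. It sends $x^\alpha g^q$ to $x^{\alpha/q}g$ if $\alpha\in q\mathbb Z^n$, and to $0$ otherwise.
\end{proof}

\subsection{The Cartier operator}
Let $\mathcal T\colon\Omega^n_{K/k}\to\Omega^n_{K/k}$ be the iterate of the Cartier operator corresponding to $q$ \cite[\S1.3]{BK05}. It is additive, it satisfies $\mathcal T(g^q\eta)=g\mathcal T(\eta)$, and it preserves regular forms on smooth varieties. In terms of any frame, $\mathcal T(h\omega_x)=\varphi_0(h)\omega_x$.

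\begin{lemma}\label{cartier}
For every prime divisor $E$ and every $h\in K^\times$,
$$\ord_E\varphi_\alpha(h)+\ord_E(x^{\alpha/q})+A_x(E)\ge\frac{\ord_E(h)+A_x(E)}{q}.$$
\end{lemma}

\begin{proof}
Let $z$ be a uniformizer at $E$, and let $\eta$ be a form of order $s$. Then $z^{-q\lfloor s/q\rfloor}\eta$ is regular at the generic point of $E$, which is a smooth point. Hence
$$1+\ord_E\mathcal T(\eta)\ge1+\lfloor s/q\rfloor\ge(1+s)/q.$$
Apply this to $\eta=x^{-\alpha}h\omega_x$, for which $\mathcal T(\eta)=\varphi_\alpha(h)\omega_x$.
\end{proof}

\section{Factorization of rational functions}\label{fact}

The characteristic of $k$ is again arbitrary.

\subsection{Factorization on a model}

\begin{theorem}\label{factor}
Let $Y$ be a model, $x$ a frame and $f\in K^\times$. Let $\theta_1,\dots,\theta_\ell\ge0$ be real numbers with sum $1$. Then $f$ is a finite sum of nonzero terms $x^\beta g_1\cdots g_\ell$, with $\beta\in\mathbb Z^n$ and $g_i\in K$, each of which has the following property. There are $\gamma_1,\dots,\gamma_\ell\in[0,1]^n$ with sum $\beta$ such that, for all $i$ and all prime divisors $E$ on $Y$:
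\begin{enumerate}
\item[(a)] $\ord_E(g_i)+\ord_E(x^{\gamma_i})+A_x(E)\ge\theta_i\ord_E(f)$;
\item[(b)] $\ord_E(g_i)\ge0$ if $E$ is plain and $\ord_E(f)\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
In characteristic $0$, replace $Y$ by a projective resolution. We first reduce the theorem to a statement about finitely many vector spaces.

Let $\Sigma$ be the finite set of prime divisors on $Y$ that are not plain or have $\ord_E(f)\ne0$. Fix an integer $M$ with $M\ge1+|\ord_E(f)|+b_x(E)$ for all $E\in\Sigma$. A \emph{type} consists of a vector $\beta\in\{0,\dots,\ell\}^n$ and divisors $D_i=-\sum_{E\in\Sigma}d_{i,E}E$ for $1\le i\le\ell$, where the $d_{i,E}$ are integers with $|d_{i,E}|\le M$.

Call a type \emph{$\delta$-admissible} if there are $\gamma_i\in[0,1]^n$ with sum $\beta$ such that the following holds for all $E\in\Sigma$: with $d_{i,E}$ in place of $\ord_E(g_i)$, condition (b) is true, and (a) is true after subtracting $\delta$ from its right side. There are finitely many types, and the $\gamma_i$ range over a compact set. So there is $\delta\in(0,1]$ such that every $\delta$-admissible type is $0$-admissible.

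A section of $D_i$ satisfies (a) and (b) automatically at each $E\notin\Sigma$. It therefore suffices to prove that
\begin{equation}\label{span}
f\in\sum_{0\text{-admissible types}}x^\beta H^0(Y,D_1)\cdots H^0(Y,D_\ell).
\end{equation}

Suppose that $k$ has characteristic $p$. Choose a power $q\ge M/\delta$ of $p$, and integers $a_i\ge0$ with sum $q$ and $|a_i-q\theta_i|\le1$. Consider a nonzero term in Lemma \ref{identity}, and put $g_i=\varphi_{\alpha_i}(f^{a_i})$ and $\gamma_i=\alpha_i/q$. If $E$ is plain and $\ord_E(f)\ge0$, Lemma \ref{cartier} gives $\ord_E(g_i)+1>0$, which is (b). For $E\in\Sigma$, the same lemma gives (a) with an error of at most $M/q\le\delta$. In particular $\ord_E(g_i)\ge-M$. The numbers $d_{i,E}=\min\{\ord_E(g_i),M\}$ therefore define a $\delta$-admissible type with $g_i\in H^0(Y,D_i)$. This proves \eqref{span}.

Suppose that $k$ has characteristic $0$. Spread out $Y$, $\Sigma$, $f$ and $x$ over a finitely generated $\mathbb Z$-algebra $B\subset k$. After inverting an element of $B$, the geometric fibers of $Y$ are smooth projective varieties, the members of $\Sigma$ restrict to distinct prime divisors, and the divisors of $f$, $x_j$ and $\omega_x$ have the same coefficients on every fiber as on $Y$. Thus the $0$-admissible types are the same on every fiber.

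Choose a divisor $D_0$ supported on $\Sigma$, so large that $f$ and the products in \eqref{span} lie in $H^0(D_0)$ on $Y$ and on all fibers. After localizing $B$ further, the finitely many modules $H^0(Y_B,D_i)$ and $H^0(Y_B,D_0)$ are free and commute with base change. We may also assume that the quotient $Q$ of $H^0(Y_B,D_0)$ by the sum of products in \eqref{span} is free. By the case of characteristic $p$, the class of $f$ in $Q$ vanishes at every closed point of $\Spec B$. Since $B$ is a Jacobson domain, this class is zero.
\end{proof}

\subsection{Factorization along Abhyankar valuations}
Fix a model $X$ and a frame $x$, and let $\theta\in[0,1]$. We call $h\in K^\times$ a \textbf{$\theta$-factor} of $f$ if, for every prime divisor $E$ on $X$,
$$\ord_E(h)\ge\theta\ord_E(f)-b_x(E),$$
and if moreover $\ord_E(h)\ge0$ whenever $E$ is plain and $\ord_E(f)\ge0$.

\begin{corollary}\label{valfactor}
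Let $\nu$ be a real-valued Abhyankar valuation, possibly trivial, and let $\eps>0$. Suppose that $x$ is adapted to $\nu$ and $\sum_j|\nu(x_j)|\le\eps$. Let $f\in K^\times$.
\begin{enumerate}
\item If $\theta_1,\dots,\theta_\ell\ge0$ have sum $1$, then $f$ is a sum of products $h_1\cdots h_\ell$ in which $h_i$ is a $\theta_i$-factor of $f$ and
$$\nu(h_i)\ge\theta_i\nu(f)+\eta_i,\qquad\sum_i\eta_i=0,\qquad|\eta_i|<\eps.$$
The real numbers $\eta_i$ may depend on the product.
\item Let $\mu$ be a flag valuation such that the $\mu(x_j)$ are the standard basis of $\mathbb Z^n$. For each $\theta\in[0,1]$ there is a $\theta$-factor $h$ of $f$ with
$$\mu(h)=\lfloor\theta\mu(f)\rfloor\qquad\text{and}\qquad\nu(h)\ge\theta\nu(f)-\eps.$$
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{factor} on a model that dominates $X$ and the models given by Lemma \ref{monomial} for $\nu$ (if nontrivial) and for $\mu$ (in part (2)). For each $b\in\{0,1\}^n$, conditions (a) and (b) show that $x^bg_i$ is a $\theta_i$-factor of $f$.

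Work in the regular local ring $\mathcal O$ of Lemma \ref{monomial}, for either valuation. By (b), the function $g_i$ has no poles on $\Spec\mathcal O$ other than the $E_j$. Since $A_x(E_j)=0$, we obtain
\begin{equation}\label{local}
g_i=r_i\prod_jz_j^{\ord_{E_j}(g_i)}\ \text{ with }r_i\in\mathcal O,\qquad\ord_{E_j}(g_i)+\ord_{E_j}(x^{\gamma_i})\ge\theta_i\ord_{E_j}(f).
\end{equation}
For the valuation $\nu$, multiply these inequalities by $\nu(z_j)>0$ and add them. As $f$ and the members of $x$ are units times monomials, this gives
\begin{equation}\label{nu}
\nu(g_i)+\nu(x^{\gamma_i})\ge\theta_i\nu(f).
\end{equation}
This inequality is obvious if $\nu$ is trivial.

(1) The $\gamma_i$ have integral sum $\beta$. By rounding each coordinate up or down, we can choose $b_i\in\{0,1\}^n$ with sum $\beta$ such that all coordinates of $b_i-\gamma_i$ have absolute value less than $1$. Take $h_i=x^{b_i}g_i$ and $\eta_i=\nu(x^{b_i-\gamma_i})$, and use \eqref{nu}.

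(2) Take $\ell=2$ and $(\theta_1,\theta_2)=(\theta,1-\theta)$, and consider \eqref{local} for $\mu$. Summing over $i$ shows that each quotient $x^\beta g_1g_2/f$ lies in $\mathcal O$. These quotients add up to $1$, so one of them is a unit. For that term the $r_i$ are units, and all the inequalities in \eqref{local} are equalities. Hence $\mu(g_1)+\gamma_1=\theta\mu(f)$. The function $h=x^{\lfloor\gamma_1\rfloor}g_1$ then has $\mu(h)=\lfloor\theta\mu(f)\rfloor$, and \eqref{nu} gives the bound on $\nu(h)$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{proofB}

\begin{proof}[Proof that (1) implies (2)]
Write $A$ as a localization of a normal affine domain $A_0$, and let $X$ be a model containing $\Spec A_0$. Choose a frame $x$ by Lemma \ref{frames}. Choose a nonzero $c\in A_0$ with $\ord_E(c)\ge b_x(E)$ for the finitely many prime divisors $E$ of $\Spec A_0$ that are not plain.

Let $f\in\fa_{\ell m}$ be nonzero. After multiplying by a unit of $A$, we may assume that $f\in A_0$. Corollary \ref{valfactor}(1), with $\theta_i=1/\ell$, writes $c^\ell f$ as a sum of products $(ch_1)\cdots(ch_\ell)$. Each $ch_i$ has no pole on $\Spec A_0$, so it lies in $A_0$. Finally, $\nu(ch_i)\ge m+\nu(c)+\eta_i$, where $\sum\eta_i=0$ and $|\eta_i|<\eps$.
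\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Let $\fm$ be the maximal ideal of $A$, let $\kappa=A/\fm$, and put
$$d=\dim A,\qquad d'=\rr\nu+\td\kappa_\nu/\kappa.$$
Since $\td K/k=d+\td\kappa/k$, it suffices to show that $d\le d'$. We do so by comparing two bounds on the growth of $\length(A/\fa_m)$. These lengths are finite because $\fa_m$ contains a power of $\fm$.

\emph{Step 1: each power of $\fm$ contains some $\fa_m$.} The completion $\widehat A$ is a domain, because $A$ is normal and excellent. Let $H=\bigcap_m\fa_m\widehat A$. Since $A/\fa_m=\widehat A/\fa_m\widehat A$, we have $H\cap A=0$. The ideal $H$ is prime. Indeed, two elements outside $\fa_m\widehat A$ are congruent modulo $\fa_{2m}\widehat A$ to elements of $A$ of value less than $m$, so their product is outside $\fa_{2m}\widehat A$.

By Chevalley's lemma in $\widehat A/H$, for each $r$ we have $\fa_m\widehat A\subseteq H+\fm^r\widehat A$ when $m\gg0$. Condition (2) with $\ell=2$ now gives, for $m\gg0$,
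$$c^2H\subseteq c^2\fa_{2m}\widehat A\subseteq\fa_{m-\eps}^2\widehat A\subseteq H^2+\fm^r\widehat A.$$
As $r$ is arbitrary, $c^2H\subseteq H^2$. Since $c\notin H$, localizing at $H$ and applying Nakayama's lemma gives $H=0$. Hence $\fa_m\subseteq\fm^r$ for $m\gg0$.

\emph{Step 2: the lower bound.} Given $r$, choose $m\in\mathbb N$ with $\fa_{m-\eps}\subseteq\fm^r$. Then $c^\ell\fa_{\ell m}\subseteq\fm^{r\ell}$ for all $\ell$, so $A/\fa_{\ell m}$ surjects onto $(c^\ell A+\fm^{r\ell})/\fm^{r\ell}$. Therefore
\begin{align*}
\length(A/\fa_{\ell m})&\ge\length(A/\fm^{r\ell})-\ell\cdot\length\big(A/(cA+\fm^{r\ell})\big)\\
&\ge(C_1r^d-C_2r^{d-1})\ell^d,
\end{align*}
where $C_1,C_2>0$ do not depend on $r$ or $\ell$. Fix $r$ so large that the coefficient of $\ell^d$ is positive.

\emph{Step 3: the upper bound.} The graded ring $\gr A=\bigoplus_\lambda\fa_\lambda/\fa_{>\lambda}$ is a domain of transcendence degree at most $d'$ over $\kappa$. Let $W$ be the sum of its pieces of degree less than $1+\nu(c)+\eps$. This is a finite-dimensional $\kappa$-vector space.

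If $f\in A$ has $\nu(f)<\ell$, apply (2) with $m=\nu(f)/\ell$. It writes $c^\ell f$ as a sum of products $g_1\cdots g_\ell$ with
$$\nu(g_i)\ge m_i,\qquad\sum_im_i=\nu(c^\ell f),\qquad m_i<1+\nu(c)+\eps.$$
Only products with $\nu(g_i)=m_i$ for all $i$ contribute to the initial form of $c^\ell f$, so this initial form lies in $W^\ell$. Multiplication by the initial form of $c^\ell$ thus embeds the part of $\gr A$ of degree less than $\ell$ into $W^\ell$. It follows that
$$\length(A/\fa_\ell)\le\dim_\kappa W^\ell=O(\ell^{d'}).$$
Together with Step 2, this gives $d\le d'$.
\end{proof}

\section{Section rings}\label{rings}

\subsection{Essential divisors}
We treat the global and local situations together.

\begin{setup}\label{setup}
Let $X$ be a model of dimension $n\ge2$, let $L$ be a big integral Weil divisor on $X$, and let $R=R(X,L)$. We are given a valuation $\nu$ as in one of the following cases, and $\eps$ as in Theorem \ref{A}.
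\begin{enumerate}
\item[(I)] $\nu$ is trivial. Put $\Lambda=\mathbb Z\times\{0\}$ and $\mathcal C=\mathbb N\times\{0\}$.
\item[(II)] $\nu$ is a real-valued Abhyankar valuation centered at a closed point $\xi$, and $L$ is a hyperplane section missing $\xi$. Let $\delta>0$ be the least value of $\nu$ on the maximal ideal of $\xi$. Put $\Lambda=\mathbb Z\times\mathbb R$ and $\mathcal C=\{(N,\lambda)\in\mathbb N\times\mathbb R:|\lambda|\le\delta N/2\}$.
\end{enumerate}
\end{setup}

In neither case is $\nu$ equivalent to a prime divisor on $X$. For $F=ft^N$ with $f\in K^\times$ and $N\in\mathbb Z$, set
$$w_E(F)=\ord_E(f)+N\coef_E(L),\qquad\nu(F)=\nu(f),\qquad\deg F=(N,\nu(f))\in\Lambda.$$
For a homogeneous ideal $I\subseteq R$ and $z=(N,\lambda)\in\Lambda$, let $I(z)=\{F\in I_N:\nu(F)\ge\lambda\}$.

Each $w_E$ extends to a discrete valuation of $K(t)$, by taking the minimum over homogeneous components. We have $R=K[t]\cap\bigcap_E\{w_E\ge0\}$, so $R$ is a Krull domain with fraction field $K(t)$. Its localizations at height one primes occur among the valuation rings of the $w_E$ and the localizations of $K[t]$ \cite[Theorem 12.3]{Mat89}.

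Call a prime divisor $P$ on $X$ \textbf{essential} if the valuation ring of $w_P$ is such a localization of $R$. Let $\fp_P$ denote the corresponding homogeneous prime. The ideal $R_+$ has residue field $k$, whereas the $w_E$ and the $t$-adic valuation have larger residue fields. So $\fp_P\ne R_+$, and the $t$-adic valuation ring is not a localization of $R$. The other valuations coming from $K[t]$ vanish on homogeneous elements. We conclude:
\begin{enumerate}
\item[(K1)] An element $F=ft^N$ lies in $R$ if and only if $w_P(F)\ge0$ for all essential $P$.
\item[(K2)] If $S$ and $T$ are disjoint finite sets of essential divisors, there are homogeneous $c\in R_+$ with $w_P(c)=0$ for $P\in S$ and $w_Q(c)$ arbitrarily large for $Q\in T$.
\end{enumerate}
For (K2), apply homogeneous prime avoidance to $R_+\cap\bigcap_{Q\in T}\fp_Q$ and take powers.

A \emph{divisorial ideal} will mean an ideal spanned by the homogeneous $F$ with $w_P(F)\ge n_P$ for all essential $P$, where the $n_P\ge0$ are integers, almost all zero. This includes $R$ itself. Two homogeneous elements are \emph{coprime} if no $\fp_P$ contains both.

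\subsection{Multipliers avoiding given divisors}
Fix a frame $x$ and an element $\tau\in K^\times t$. Let $T(x,\tau)$ be the finite set of prime divisors on $X$ that are not plain or have $w_E(\tau)\ne0$. Suppose that $F=f\tau^N\in R$ with $N>0$, and that $h$ is an $(m/N)$-factor of $f$. The definition of a factor gives
\begin{equation}\label{graded}
w_E(h\tau^m)\ge-b_x(E)\ \text{ for all }E,\qquad w_E(h\tau^m)\ge0\ \text{ for }E\notin T(x,\tau).
\end{equation}
Also $\nu(h\tau^m)-\frac mN\nu(F)=\nu(h)-\frac mN\nu(f)$, so the estimates on $\nu$ in Corollary \ref{valfactor} pass to homogeneous elements.

\begin{proposition}\label{multiplier}
Let $S$ be a finite set of essential divisors. There are $a>0$ and a nonzero $c\in R_a$, with $w_P(c)=0$ for all $P\in S$, that have the following property. Let $m_1,\dots,m_\ell\in\mathbb N$ have sum $N$, and let $F\in R_N$ be nonzero. Then $c^\ell F$ is a sum of products $F_1\cdots F_\ell$ with $F_i\in R_{m_i+a}$ and
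$$\nu(F_i)\ge\frac{m_i}N\nu(F)+\nu(c)+\eta_i,\qquad\sum_i\eta_i=0,\qquad|\eta_i|<\eps.$$
\end{proposition}

\begin{proof}
Choose $x$ by Lemma \ref{frames}(1) so that the members of $S$ are plain. By weak approximation, choose $\tau$ with $w_P(\tau)=0$ for $P\in S$. Then $T(x,\tau)$ is disjoint from $S$. By (K2), choose $c$ with $w_P(c)=0$ on $S$ and $w_E(c)\ge b_x(E)$ for all essential $E\in T(x,\tau)$.

Write $F=f\tau^N$ and apply Corollary \ref{valfactor}(1) with $\theta_i=m_i/N$. The elements $F_i=ch_i\tau^{m_i}$ lie in $R$ by \eqref{graded} and (K1), and they have the required values.
\end{proof}

\subsection{Second differences}
In this subsection $z=(N,\lambda)$ ranges over $\mathcal C$, and implied constants do not depend on $z$. For an essential divisor $P$ and $z'\in\Lambda$, put
$$r_P(z')=\dim R(z')/\fp_P(z').$$

\begin{lemma}\label{restricted}
There is a function $V_P$ on $\mathcal C$ such that, for every fixed $s\in\Lambda$,
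$$r_P(z+s)=V_P(z)+O(N^{n-2}).$$
\end{lemma}

\begin{proof}
Choose $\tau\in K^\times t$ with $w_P(\tau)=0$, and a flag valuation $\mu$ along $P$. Put $\mu(f\tau^N)=\mu(f)$, so that the first coordinate of $\mu$ is $w_P$. Since $\mu$ has residue field $k$,
\begin{equation}\label{count}
r_P(z')=\#\{\mu(F):0\ne F\in R(z'),\ w_P(F)=0\}.
\end{equation}
We regard these vectors as elements of $\mathbb Z^{n-1}$. For $z'=(N',\lambda')\in\Lambda$ with $N'>0$, let $\Delta(z')\subseteq\mathbb R^{n-1}$ be the closure of
$$\{\mu(F)/\ell:\ \ell\in\mathbb N,\ 0\ne F\in R(\ell z'),\ w_P(F)=0\}.$$
Taking products and powers shows that $\Delta(z')+\Delta(z'')\subseteq\Delta(z'+z'')$, and that $\Delta(jz')=j\Delta(z')$ for $j\in\mathbb N$. In particular $\Delta(z')$ is convex. It lies in a cube of side $O(N')$, by \cite[Lemma 1.10]{LM09} applied to an ample Cartier divisor that is at least $L$. Put $V_P(z')=\vol\Delta(z')$. We may assume below that $N$ is large, since all the quantities involved are bounded when $N$ is bounded.

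\emph{Step 1: $V_P(z+s)=V_P(z)+O(N^{n-2})$.} In case (I), every $\Delta(z')$ is nonempty because $\fp_P\ne R_+$. In case (II), $\Delta(z')$ is nonempty when $\lambda'\le\delta N'$. To see this, take the $N'$-th power of a hyperplane section that contains $\xi$ but not $P$.

Fix $s,s'\in\Lambda$. For a small constant $\sigma>0$, put $j=\lfloor\sigma N\rfloor$ and
$$z''=(j+1)(z+s')-j(z+s)=z+s'+j(s'-s).$$
If $\sigma$ is small enough and $N$ is large, the first coordinate of $z''$ is at least $3N/4$, and in case (II) its second coordinate is at most $3\delta N/4$. So $\Delta(z'')\ne\emptyset$. The inclusion $j\Delta(z+s)+\Delta(z'')\subseteq(j+1)\Delta(z+s')$ then gives
$$V_P(z+s)\le(1+1/j)^{n-1}V_P(z+s')=V_P(z+s')+O(N^{n-2}).$$
By symmetry in $s$ and $s'$, this proves the claim.

\emph{Step 2: the upper bound.} A convex set in $\mathbb R^{n-1}$ of diameter $O(N)$ contains at most its volume plus $O(N^{n-2})$ lattice points. By \eqref{count} and Step 1,
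$$r_P(z+s)\le V_P(z)+O(N^{n-2}).$$

\emph{Step 3: the lower bound.} Choose a frame $x$ by Lemma \ref{frames}(2). By (K2), choose a homogeneous $c\in R$ with $w_P(c)=0$ and $w_E(c)\ge b_x(E)$ for all essential $E\ne P$ in $T(x,\tau)$. Put $s_0=\deg c$ in case (I), and $s_0=\deg c-(0,\eps)$ in case (II).

Let $F=f\tau^{\ell N'}\in R(\ell z')$ have $w_P(F)=0$. Corollary \ref{valfactor}(2) gives a $(1/\ell)$-factor $h$ of $f$ with $\mu(h)=\lfloor\mu(F)/\ell\rfloor$ and $\nu(h)\ge\nu(f)/\ell-\eps$. In particular $\ord_P(h)=0$. By \eqref{graded} and (K1), the element $G=ch\tau^{N'}$ satisfies
$$G\in R(z'+s_0),\qquad w_P(G)=0,\qquad\mu(G)=\mu(c)+\lfloor\mu(F)/\ell\rfloor.$$
By \eqref{count}, as $\ell$ and $F$ vary there are at most $r_P(z'+s_0)$ distinct vectors $\lfloor\mu(F)/\ell\rfloor$. The translates of $[0,1]^{n-1}$ by these vectors cover $\Delta(z')$. Hence $V_P(z')\le r_P(z'+s_0)$. Taking $z'=z+s-s_0$ and using Step 1 completes the proof.
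\end{proof}

\begin{proposition}\label{second}
Let $I$ be a divisorial ideal, and let $c,c'\in R$ be nonzero, homogeneous and coprime. There is a constant $C$ with the following property. Let $\ell\in\mathbb N$ and $z=(N,\lambda)$, and suppose that $z-i\deg c-j\deg c'\in\mathcal C$ for all $0\le i,j<\ell$. Then
$$\dim\frac{I(z)}{c^\ell I(z-\ell\deg c)+c'^\ell I(z-\ell\deg c')}\le C\ell^2N^{n-2}.$$
\end{proposition}

\begin{proof}
Let $J$ be a divisorial ideal given by integers $n_Q$, and let $J'$ be obtained from it by increasing one $n_P$ by $1$. Since $\fp_P$ is homogeneous, it contains a homogeneous $\pi$ with $w_P(\pi)=1$. By (K2), choose a homogeneous $b\in R$ with $w_P(b)=0$ and $w_Q(b)\ge n_Q+n_Pw_Q(\pi)$ for all essential $Q\ne P$. By (K1), multiplication by $b\pi^{n_P}$ embeds $R/\fp_P$ into $J/J'$, and multiplication by $b\pi^{-n_P}$ embeds $J/J'$ into $R/\fp_P$. Both maps shift $\deg$ by a fixed element of $\Lambda$. Lemma \ref{restricted} therefore gives, for each fixed $s\in\Lambda$,
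$$\dim J(z+s)/J'(z+s)=V_P(z)+O(N^{n-2}).$$

By (K1), one passes from $I$ to $cI$ by finitely many such steps, $w_P(c)$ of them at $P$. Writing $h(z)=\dim I(z)$, we obtain
$$h(z+s)-h(z+s-\deg c)=\sum_Pw_P(c)V_P(z)+O(N^{n-2}).$$
Subtracting the case $s=-\deg c'$ from the case $s=0$ gives, for $z\in\mathcal C$,
$$D(z)\coloneqq h(z)-h(z-\deg c)-h(z-\deg c')+h(z-\deg cc')=O(N^{n-2}).$$

Since $c$ and $c'$ are coprime, $c^\ell I\cap c'^\ell I=(cc')^\ell I$. So the dimension in the statement equals
$$h(z)-h(z-\ell\deg c)-h(z-\ell\deg c')+h(z-\ell\deg cc').$$
This is the sum of the $\ell^2$ numbers $D(z-i\deg c-j\deg c')$ for $0\le i,j<\ell$, and each of them is $O(N^{n-2})$.
\end{proof}

\section{Consequences}\label{cons}

In Setup \ref{setup}, apply Proposition \ref{multiplier} with $S=\emptyset$ to obtain $c\in R_a$. Apply it again, with $S$ the set of essential $P$ for which $w_P(c)>0$, to obtain $c'\in R_{a'}$. Then $c$ and $c'$ are coprime. We use this pair in each of the proofs below.

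\subsection{Proof of Theorem \ref{A}}
Replace the variety by a normal projective closure of an affine neighborhood of the center $\xi$, and use case (II) of Setup \ref{setup}. Let $(A,\fm)$ be the local ring of $\xi$. Put $M=\lceil4m/\delta\rceil$ and $z=(M,m)$. Then $\fm^M\subseteq\fa_m$, so
$$\fm^{\ell M}\subseteq\fa_m^\ell\subseteq\fa_{m,\eps}^{\langle\ell\rangle}\subseteq\fa_{\ell m}.$$
For bounded $m$, the theorem follows from $\length(A/\fm^{\ell M})=O(\ell^n)$. We may therefore assume that $M\ge2(a+a')$ and $m\ge\nu(cc')$.

The space $H^0(X,\ell ML)$ contains all polynomials of degree at most $\ell M$ in affine coordinates at $\xi$, so it surjects onto $A/\fm^{\ell M}$. Hence setting $t=1$ gives a surjection
$$R(\ell z)\longrightarrow\fa_{\ell m}/\fa_{m,\eps}^{\langle\ell\rangle}.$$
Proposition \ref{multiplier}, with all $m_i=M-a$, shows that its kernel contains $c^\ell R(\ell z-\ell\deg c)$. In the same way, the kernel contains $c'^\ell R(\ell z-\ell\deg c')$.

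For $0\le i,j<\ell$, the point $\ell z-i\deg c-j\deg c'$ has first coordinate at least $\ell M/2$. Its second coordinate lies between $0$ and $\ell m\le\delta\ell M/4$. So this point lies in $\mathcal C$, and Proposition \ref{second} gives
$$\length\big(\fa_{\ell m}/\fa_{m,\eps}^{\langle\ell\rangle}\big)\le C\ell^2(\ell M)^{n-2}=O(\ell^nm^{n-2}).$$
For divisorial $\nu$ and $m\in\mathbb N$, the left side is $\length(A/\fa_m^\ell)-\length(A/\fa_{\ell m})$. Dividing by $(\ell m)^n/n!$ and letting $\ell\to\infty$ gives the statement on multiplicities. \qed

\subsection{Proof of Theorem \ref{C}}
Use case (I), and let $m_0=a+a'$. By Proposition \ref{multiplier},
$$c^\ell R_{N-\ell a}+c'^\ell R_{N-\ell a'}\subseteq R_{m_1}\cdots R_{m_\ell}.$$
Since $N-ia-ja'>0$ for $0\le i,j<\ell$, Proposition \ref{second} bounds the codimension of the left side in $R_N$ by $C\ell^2N^{n-2}$.

For large $m$, the algebra $\bigoplus_\ell(R_m)^\ell$ is the homogeneous coordinate ring of the birational image of $X$ under $|mL|$. Hence $\dim(R_m)^\ell=(mL)^{[n]}\ell^n/n!+o(\ell^n)$. Take all $m_i=m$, divide by $(\ell m)^n/n!$, and let $\ell\to\infty$. \qed

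\subsection{Proof of Corollary \ref{D}}
First let $R=R(X,L)$ for a big $\mathbb Q$-divisor $L$. Choose $r\in\mathbb N$ such that $rL$ is integral, and apply case (I) to $R'=\bigoplus_NR_{rN}=R(X,rL)$. The $w_P$ extend to $\mathbb Q$-valued functions on all elements $F=ft^N$. Such an $F$ lies in $R$ if and only if $F^r\in R'$, that is, if and only if $w_P(F)\ge0$ for all $P$ essential for $R'$.

For a residue class $j$ modulo $r$, let $M_j=\bigoplus_{N\equiv j}R_N$, and choose a nonzero homogeneous $u_j\in R$ of degree congruent to $-j$. Then $u_jM_j$ is the divisorial ideal of $R'$ with $n_P=\lceil w_P(u_j)\rceil$. Proposition \ref{second} with $\ell=1$, applied to these $r$ ideals, gives
$$\dim\big(R/(cR+c'R)\big)_N=O(N^{n-2}).$$
In large degrees $cR+c'R$ is contained in $R_+^2$. Hence $\dim(R_+/R_+^2)_N=O(N^{n-2})$, as required.

Now let $R=k[V]^G$. We recall why $R$ is a section ring of the above kind, up to rescaling its grading. Let $K$ be the field of quotients of homogeneous elements of $R$ of equal degree. It is finitely generated, of transcendence degree $n$. Let $t$ be a quotient of homogeneous elements of $R$ with least positive degree. Then $R\subseteq K[t]$ has fraction field $K(t)$. For $N\ge0$, an element $ft^N$ lies in $R$ exactly when
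\begin{equation}\label{inv}
\ord_\pi(f)+N\ord_\pi(t)\ge0\quad\text{for all irreducible }\pi\in k[V].
\end{equation}
If $\ord_\pi$ is trivial on $K$, then $\ord_\pi(t)\ge0$ because $R_+\ne0$, so $\pi$ imposes no condition. Otherwise $\ord_\pi$ restricts to a multiple of a divisorial valuation of $K$, by Abhyankar's inequality applied to $k(V)/K$.

For any model $X$ of $K$, the rational map $V\dashrightarrow X$ is flat on a dense open set. So all but finitely many of these restrictions are prime divisors on $X$, and all but finitely many prime divisors on $X$ arise in this way. After passing to a higher model, every nontrivial restriction has the form $e_\pi\ord_{E_\pi}$ with $E_\pi$ on $X$.

Define $L$ as follows. If $E=E_\pi$ for some $\pi$, let $\coef_E(L)$ be the minimum of $\ord_\pi(t)/e_\pi$ over the finitely many such $\pi$. This is zero for almost all $E$. For each of the finitely many remaining $E$, extend $\ord_E$ to a real-valued valuation of $k(V)$. On polynomials this valuation is bounded below by a constant times the degree. Hence there is an integer $C_E$ with $\ord_E(f)\ge-C_EN$ whenever $ft^N\in R$, and we set $\coef_E(L)=C_E$. By \eqref{inv}, $R=R(X,L)$. The divisor $L$ is big because $R$ has fraction field $K(t)$. \qed

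\subsection{Examples}\label{examples}
The first two examples show that the estimates have the right order. The third shows that they fail for more general valuations and linear series.

\begin{example}[Theorem \ref{A} is sharp]
Let $\nu$ be the monomial valuation on $k[y_1,\dots,y_n]$ with weights $(1,2,\dots,2)$. Let $m\ge3$ be odd and let $\ell\ge2$. A monomial in $\fa_m$ that is not divisible by $y_1$ has value at least $m+1$. So a monomial in $\fa_m^\ell$ with $y_1$-exponent $j$ has value at least $\ell m+\ell-j$.

Thus monomials with $y_1$-exponent $j$ and value $\ell m+s$ lie in $\fa_{\ell m}\setminus\fa_m^\ell$ whenever $j,s\ge0$ and $j+s<\ell$. There are $\lfloor\ell^2/4\rfloor$ such pairs with $j+s\equiv\ell\pmod2$. Each contributes all monomials in $y_2,\dots,y_n$ of one degree, and this degree is at least $\ell(m-1)/2$. Hence $\length(\fa_{\ell m}/\fa_m^\ell)$ is at least a positive constant times $\ell^nm^{n-2}$.
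\end{example}

\begin{example}[Theorem \ref{C} and Corollary \ref{D} are sharp]
Suppose that $k$ is not algebraic over a finite field. Zariski's surface $S$ is the blowup of twelve suitable points on a smooth plane cubic \cite{Zar62}, \cite[\S2.3.A]{Laz04}. Let $B$ be the strict transform of the cubic, and let $D$ be the sum of $B$ and the pullback of a line. Then $D^2=4$, $D\cdot B=0$ and $B^2=-3$. For every $m\ge1$, the curve $B$ is fixed in $|mD|$, and $|mD-B|$ is free.

On $X=S\times\mathbb P^{n-2}$, let $L$ be the sum of the pullbacks of $D$ and a hyperplane. For large $m$,
$$\vol(L)-\frac{(mL)^{[n]}}{m^n}=\binom n2\frac3{m^2}.$$
Every product of two sections of positive degree vanishes twice along $B\times\mathbb P^{n-2}$. Hence $R(X,L)$ needs at least $\binom{N+n-2}{n-2}$ generators of degree $N$. For $\ell=2$, the cokernel in Theorem \ref{C} has at least this dimension.
\end{example}

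\begin{example}
Following \cite{ELS03,Dat17}, let $\nu$ be the order of vanishing along a transcendental arc $(y_1,y_2)=(u,q(u))$ through the origin of $\mathbb A^2$. This valuation is not Abhyankar. For $m\in\mathbb N$, the ideal $\fa_m$ is generated by a regular sequence and has colength $m$. Hence $\length(\fa_{\ell m}/\fa_m^\ell)=m\ell(\ell-1)/2$, which is not $O(\ell^2)$ uniformly in $m$.

Similarly, Theorem \ref{C} needs complete linear series. The forms on $\mathbb P^n$ divisible by a fixed linear form make up a graded linear series of volume $1$. Its $m$-th moving self-intersection number is $(m-1)^n$, so the relative error has order $1/m$.
\end{example}

\end{document}
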